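\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\disc}{Disc}
\DeclareMathOperator{\Nr}{N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
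\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Non-vanishing of Artin $L$-functions]{Non-vanishing of Artin $L$-functions for Quartic and Dihedral Fields with a Given Resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a cubic number field. We show that for large $X$ at least $X^{1/3-\varepsilon}$ quartic fields $K$ with cubic resolvent $E$ and $|\disc(K)|\leq X$ satisfy $\zeta_K(1/2)<0$. In particular, $\zeta_K(1/2)\neq 0$ for infinitely many $A_4$-quartic fields. We also prove that infinitely many two-dimensional Artin $L$-functions with any given dihedral image do not vanish at the central point. The base field can be any number field.

The proof arranges the central values in a matrix and compares it with a positive semi-definite one. It uses no cancellation in character sums.
\end{abstract}
\maketitle

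\section{Introduction}
We prove the following non-vanishing theorem.
\begin{thm}\label{thm:main}
Let $E/F$ be an extension of number fields of degree $2$ or $3$. There is a constant $c>0$ such that the following holds for every $\varepsilon>0$.
\begin{enumerate}
\item Assume $[E:F]=3$. For all large $X$ there are at least $X^{1/3-\varepsilon}$ quartic extensions $K/F$ with cubic resolvent $E$ and $|\disc(K)|\leq X$ for which the Artin $L$-function $L(s,\rho_K)=\zeta_K(s)/\zeta_F(s)$ satisfies
\begin{equation*}
L(1/2,\rho_K)\geq c\log X\;.
\end{equation*}
\item Assume $[E:F]=2$ and fix $r\geq 3$. For all large $X$ there are at least $X^{1/3-\varepsilon}$ dihedral extensions $K/F$ of degree $2r$, cyclic over $E$, for which $\Gal(K/F)$ has a faithful irreducible two-dimensional representation $\rho$ with conductor of norm at most $X$ and
\begin{equation*}
L(1/2,\rho)\geq c\log X\;.
\end{equation*}
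\end{enumerate}
\end{thm}

Take $F=\mathbb{Q}$ and a cyclic cubic field $E$ with $\zeta_E(1/2)<0$. Such fields exist by \cite[Corollary 1.2]{BY}. The fields in part (1) then have Galois group $A_4$, and the zeta function of the Galois closure $\widetilde{K}$ is $\zeta_E(s)L(s,\rho_K)^3$. As $\zeta(1/2)<0$, we obtain the following.
\begin{cor}\label{cor:A4}
There are infinitely many $A_4$-quartic fields $K$ with $\zeta_K(1/2)<0$ and $\zeta_{\widetilde{K}}(1/2)<0$.
\end{cor}

A conjecture of Serre, cf.\ \cite[\S1]{SST}, asserts that the $L$-function of an irreducible Artin representation of $\mathbb{Q}$ vanishes at $s=1/2$ only if the representation is self-dual with root number $-1$. Real representations have root number $1$ by a theorem of Fr\"ohlich and Queyrut \cite{FQ}, so their central values should never vanish. Once the image of the representation is prescribed, it is already a difficult problem to find infinitely many non-zero central values. For quadratic fields this was done by Jutila \cite{Jutila}, and Soundararajan \cite{Sound} obtained a positive proportion. Cyclic cubic fields are covered by Baier and Young \cite{BY}. Shankar, S\"odergren and Templier \cite{SST} proved that $\zeta_K(1/2)<0$ for infinitely many $S_3$-cubic fields, which is the result closest to Corollary \ref{cor:A4}. Under GRH, Ahlquist \cite{Ahl26} obtains non-vanishing for $75\%$ of these fields. Durlanik treated $D_4$-quartic fields, see the account in \cite{Ahl25}.

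When the image contains the scalar $-1$ one can move inside the family by quadratic twists. In this way the infinitude in part (2) for \emph{even} $r$ follows from the work of Friedberg and Hoffstein \cite{FH}. The group $A_4$ and the dihedral groups with $r$ odd have trivial center, and no twist is available. To our knowledge, the infinitude was open for $A_4$ and for every odd $r\geq 5$, and also for $S_4$-fields with a given resolvent.

All the $L$-functions in Theorem \ref{thm:main} are Hecke $L$-functions of $E$ of a fixed order. Over a field containing the $r$-th roots of unity the family of \emph{all} characters of order $r$ is well studied \cite{FHL,BGL,DIPP}. Our characters are in addition trivial on the id\`eles of $F$, and this reduces the size of the family to roughly its square root. For example, the number of quartic fields with a given cubic resolvent and discriminant up to $X$ has order $X^{1/2}$, cf.\ \cite{CT,LoP}. The approximate functional equation thus has as many terms as the family has members.

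We obtain only a lower bound for a weighted first moment, and this limits the result in several ways. It does not give a positive proportion. It does not show that the Galois conjugates of $\rho$ have non-zero central values simultaneously, so for odd $r\geq5$ it says nothing about $\zeta_K(1/2)$. Lastly, the only local condition we can impose on a character is triviality. In particular, the fields we produce in Corollary \ref{cor:A4} are totally real.

\subsection{Subconvexity}\label{sec:subconvexity}
Write $\Nr$ for the absolute norm and $\ff(\chi)$ for the conductor of a Hecke character. Call $\theta\geq 0$ \emph{admissible} if
\begin{equation*}
|L(1/2,\chi)|\ll_{E,\varepsilon}\Nr\ff(\chi)^{\theta+\varepsilon}
\end{equation*}
for all finite order Hecke characters $\chi$ of $E$ that are trivial at the infinite places and have square-free conductor. We prove Theorem \ref{thm:main} with the exponent $1/2-\theta$ for any admissible $\theta$.
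\begin{enumerate}
\item The convexity bound \cite{Rademacher} says that $\theta=1/4$ is admissible. This gives $X^{1/4-\varepsilon}$ fields, which is enough for all the statements about infinitude.
\item Nelson \cite[Theorem 1.6]{Nelson} proves the bound above with $\theta=1/6$ over every number field, for all unitary characters with trivial infinite component and cube-free conductor. This preprint is used only to obtain the exponent $1/3$.
\item Under the Lindel\"of hypothesis $\theta=0$ is admissible and we get $X^{1/2-\varepsilon}$ fields.
\end{enumerate}

\subsection{Method of Proof}\label{sec:method}
Throughout, $E/F$ is an extension of number fields and $r$ is an integer such that
\begin{equation*}
\text{(Q)}\quad [E:F]\geq 2 \text{ and } r=2\;,\qquad\text{or}\qquad \text{(D)}\quad [E:F]=2 \text{ and } r\geq 3\;.
\end{equation*}
Fix a finite set $\Sigma$ of places of $F$ containing the infinite ones. Let $\cG$ be the group of characters $\chi$ of $\mathbb{A}_E^\times/E^\times$ with $\chi^r=1$ that are trivial on $\mathbb{A}_F^\times$ and on $E_w^\times$ for every place $w$ above $\Sigma$. The $L$-function $L(s,\chi)$ is always the primitive one. For $\chi\in\cG$ it has real coefficients and root number $1$. We recall this in \S\ref{sec:characters}, where we also deduce Theorem \ref{thm:main} from the next statement.

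\begin{thm}\label{thm:Hecke}
There is a constant $c>0$, depending only on $E/F$, such that for every admissible $\theta$, every $\varepsilon>0$ and all large $X$
\begin{equation*}
\#\left\{\chi\in\cG \text{ of exact order } r \mid \Nr\ff(\chi)\leq X,\ L(1/2,\chi)\geq c\log X\right\}\geq X^{1/2-\theta-\varepsilon}\;.
\end{equation*}
\end{thm}

We look for these characters among quotients of characters of much smaller conductor. Lemma \ref{lem:supply} provides a set $\cP$ of primes of $F$, split completely in $E$, such that
\begin{equation}\label{eq:density}
\#\{\fp\in\cP\mid \Nr\fp\leq x\}\sim \delta\,\frac{x}{\log x}
\end{equation}
for some $\delta>0$. It also provides for each $\fp\in\cP$ a character $\chi_\fp\in\cG$, tamely ramified of order $r$ at two primes above $\fp$ and unramified elsewhere. For a square-free product $\fn$ of primes in $\cP$ put $\chi_\fn=\prod_{\fp\mid\fn}\chi_\fp$. If $\fm$ and $\fn$ have greatest common divisor $\fg$, then $\chi_\fm\overline{\chi}_\fn$ ramifies above exactly those primes of $F$ that divide $\fm\fn/\fg^2$. It has exact order $r$ unless $\fm=\fn$, and its conductor is square-free with
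\begin{equation}\label{eq:conductor}
\Nr\ff(\chi_\fm\overline{\chi}_\fn)^{1/2}=\frac{\Nr\fm\,\Nr\fn}{\Nr\fg^{2}}\;.
\end{equation}

Let $\fm$ and $\fn$ run over a set $\cN$ of such ideals with norm about $Z$. The approximate functional equation suggests comparing the sum of the values $L(1/2,\chi_\fm\overline{\chi}_\fn)$ with
\begin{equation*}
\sum_{\Nr\fa\leq Z^2}\frac{1}{\sqrt{\Nr\fa}}\,\Big|\sum_{\fn\in\cN}\chi_\fn(\fa)\Big|^2\;.
\end{equation*}
All the terms here are non-negative. The ideals on which the whole group $\cG$ is trivial contribute $\gg|\cN|^2\log Z$, while the pole of $\zeta_E$ on the diagonal $\fm=\fn$ costs $O(|\cN|Z)$. There are only $O(Z)$ ideals to choose from, so the first quantity can exceed the second by at most a logarithm.

The difficulty is that the length of the approximate functional equation depends on the pair $(\fm,\fn)$. This destroys positivity, and with so small a margin the resulting error cannot be estimated trivially. We remove the dependence on $\fg$ by inserting Euler factors that respect both positivity and the functional equation. We remove the dependence on $\Nr\fm\,\Nr\fn$ by an extremal choice of weights, see Theorem \ref{thm:extremal}. The outcome is Proposition \ref{prop:moment}. Set $\eta=1/40$ and let $\omega(\fm,\fn)$ be the number of common prime factors of $\fm$ and $\fn$. The proposition states that if $\cN$ consists of products of two distinct primes of $\cP$ with norms in $[Z,e^\eta Z]$, then for suitable weights $a_\fn\in[0,1]$
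\begin{equation}\label{eq:moment}
\sum_{\fm,\fn\in\cN}a_\fm a_\fn\, 2^{\omega(\fm,\fn)}L(1/2,\chi_\fm\overline{\chi}_\fn)\geq |\cN|\,\big(A\,|\cN|\log Z-BZ\big)\;.
\end{equation}
The constants $A,B>0$ depend only on $E/F$.

The technique of discarding non-negative terms in an approximate functional equation at the price of a polar term, and then dividing by a pointwise bound, is that of Khayutin \cite{Khayutin} for class group characters, see also Michel and Venkatesh \cite{MV}. In that setting the characters form a finite group and share one conductor. Positivity of a sum over pairs of characters is familiar from the large sieve. Its formulation in terms of positive semi-definite families of Dirichlet series is due to Lichtman and Pascadi \cite[\S4]{LiP}.

We now derive Theorem \ref{thm:Hecke} from \eqref{eq:moment}.

\begin{proof}[Proof of Theorem \ref{thm:Hecke}]
By \eqref{eq:density} the series $\sum_{\fp\in\cP}\Nr\fp^{-1}$ diverges. Hence we can fix a finite set $\cK\subset\cP$ such that
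\begin{equation*}
\kappa\coloneqq\delta(e^\eta-1)\sum_{\fk\in\cK}\frac{1}{\Nr\fk}>\frac{2B}{A}\;.
\end{equation*}
Put $Z=e^{-\eta}X^{1/4}$ and
\begin{equation*}
\cN=\left\{\fk\fp\mid \fk\in\cK,\ \fp\in\cP\setminus\cK,\ Z\leq\Nr(\fk\fp)\leq e^\eta Z\right\}\;.
\end{equation*}
Then $|\cN|\sim\kappa Z/\log Z$, so for large $X$ the right hand side of \eqref{eq:moment} is at least $\frac{A}{2}|\cN|^2\log Z$.

Write $\fm=\fk\fp$ and $\fn=\fk'\fp'$. There are at most $|\cK||\cN|$ pairs with $\fp=\fp'$. For these the character $\chi_\fm\overline{\chi}_\fn=\chi_\fk\overline{\chi}_{\fk'}$ lies in a fixed finite set, so they contribute $O_\cK(|\cN|)$ to \eqref{eq:moment}. All other pairs have $\omega(\fm,\fn)\leq 1$. Call such a pair \emph{good} if $L(1/2,\chi_\fm\overline{\chi}_\fn)\geq\frac{A}{16}\log Z$. As the weights lie in $[0,1]$, the pairs with $\fp\neq\fp'$ that are not good contribute at most $\frac{A}{8}|\cN|^2\log Z$. For large $X$ we are left with
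\begin{equation*}
2\sum_{(\fm,\fn)\text{ good}}L(1/2,\chi_\fm\overline{\chi}_\fn)\geq\frac{A}{4}|\cN|^2\log Z\gg\frac{X^{1/2}}{\log X}\;.
\end{equation*}
The character of a good pair has exact order $r$, and by \eqref{eq:conductor} its conductor is square-free of norm at most $X$. Each summand is therefore $\ll X^{\theta+\varepsilon/2}$. The conductor determines the set $\{\fp,\fp'\}$, so a character arises from at most $2|\cK|^2$ good pairs. This leaves $\gg X^{1/2-\theta-\varepsilon/2}/\log X$ distinct characters, and the theorem holds with $c=A/65$.
\end{proof}

\section{Positivity in the approximate functional equation}\label{sec:positivity}
Let $r_1$ and $r_2$ be the numbers of real and complex places of $E$.
\begin{defi}
Set
\begin{equation*}
\gamma(s)\coloneqq|\disc(E)|^{s/2}\left(\pi^{-s/2}\Gamma(s/2)\right)^{r_1}\left((2\pi)^{-s}\Gamma(s)\right)^{r_2}\;,
\end{equation*}
and define for $x\in\mathbb{R}$
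\begin{equation*}
V(x)\coloneqq\frac{1}{2\pi i}\int_{\Re u=3/4}\frac{\gamma(1/2+u)}{\gamma(1/2)}\,\frac{e^{-ux}}{u\cos(\pi u/2)}\dif u\;.
\end{equation*}
\end{defi}
Clearly $V(x)\ll_E e^{-3x/4}$. We have deliberately allowed the integrand a pole at $u=1$. It prevents $V$ from decaying too fast, so that $V$ dominates its own complex translates.

\begin{lem}\label{lem:weight}
The function $V$ is positive and decreasing. It extends holomorphically to the strip $|\Im z|<\pi/2$, and for all $x\in\mathbb{R}$ and all complex $z$ with $|z|\leq 1/2$
\begin{equation*}
|V(x+z)|\leq 2V(x)\;.
\end{equation*}
\end{lem}
\begin{proof}
Euler's integral expresses $\Gamma(1/4+u/2)/\Gamma(1/4)$ and $\Gamma(1/2+u)/\Gamma(1/2)$ as two-sided Laplace transforms of probability measures on $\mathbb{R}$. Convolving these measures and translating, we get a probability measure $\nu$ such that
\begin{equation*}
\frac{\gamma(1/2+u)}{\gamma(1/2)}=\int_{\mathbb{R}}e^{ut}\dif\nu(t)\qquad(\Re u>-1/2)\;.
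\end{equation*}
Put $W(x)=\int_x^\infty\frac{\dif t}{\pi\cosh t}$. For $0<\Re u<1$ integration by parts gives
\begin{equation*}
\int_{\mathbb{R}}W(x)e^{ux}\dif x=\frac{1}{u}\int_{\mathbb{R}}\frac{e^{ux}}{\pi\cosh x}\dif x=\frac{1}{u\cos(\pi u/2)}\;.
\end{equation*}
Fourier inversion and Fubini's theorem now show that
\begin{equation}\label{eq:convolution}
V(x)=\int_{\mathbb{R}}W(x-t)\dif\nu(t)\;.
\end{equation}
In particular $V$ is positive and decreasing. For real $t$ and $|\Im z|<\pi/2$ we have
\begin{equation*}
|\cosh(t+z)|\geq\cos(\Im z)\cosh(t+\Re z)\geq\cos(\Im z)\,e^{-|\Re z|}\cosh t\;.
\end{equation*}
Thus $W(x+z)=\int_x^\infty\frac{\dif t}{\pi\cosh(t+z)}$ is holomorphic in $z$ and is bounded in absolute value by $e^{|\Re z|}W(x)/\cos(\Im z)$. Both properties pass to $V$ through \eqref{eq:convolution}. It remains to note that $e^{1/2}/\cos(1/2)<2$.
\end{proof}

The next lemma is the usual approximate functional equation, cf.\ \cite[\S5.2]{IK}, written for this weight.
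\begin{lem}\label{lem:afe}
Let $D(s)=\sum_{k\geq1}c_kk^{-s}$ converge absolutely for $\Re s>1$, and let $q>0$. Assume that $\Phi(s)=q^s\gamma(s)D(s)$ continues holomorphically to $\mathbb{C}$ except for at most simple poles at $s=0,1$, is bounded in vertical strips away from these points, and satisfies $\Phi(s)=\Phi(1-s)$. Then
\begin{equation*}
D(1/2)=2\sum_{k\geq1}\frac{c_k}{\sqrt{k}}\,V\Big(\log\frac{k}{q}\Big)-4\sqrt{2}\,\frac{\gamma(1)}{\gamma(1/2)}\,q^{1/2}\Res_{s=1}D(s)\;.
\end{equation*}
\end{lem}
\begin{proof}
Integrating term by term, we find
\begin{equation*}
I\coloneqq\frac{1}{2\pi i}\int_{\Re u=3/4}\frac{\Phi(1/2+u)}{u\cos(\pi u/2)}\dif u=q^{1/2}\gamma(1/2)\sum_{k\geq1}\frac{c_k}{\sqrt{k}}\,V\Big(\log\frac{k}{q}\Big)\;.
\end{equation*}
The integrand is odd, so the same integral over $\Re u=-3/4$ equals $-I$. Hence $2I$ is the sum of the residues at $u=0,\pm1/2$. The residue at $0$ is $q^{1/2}\gamma(1/2)D(1/2)$. Each of the other two is $2\sqrt{2}\,q\,\gamma(1)\Res_{s=1}D(s)$.
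\end{proof}

We will apply the lemma to a matrix of Dirichlet series, with $q$ depending on the entry. Multiplying the entries of a positive semi-definite matrix by $V(x-y_m-y_n)$ need not preserve positivity. The following theorem shows that a lower bound survives on one well-chosen vector.

\begin{thm}\label{thm:extremal}
Let $\cN$ be a finite set and let $y_n\in[0,\eta]$ for $n\in\cN$, where $\eta=1/40$. For $k\geq1$ let $x_k\in\mathbb{R}$ and let $C_k$ be a positive semi-definite Hermitian matrix indexed by $\cN$. Assume that $\sum_kV(x_k)|C_k(m,n)|<\infty$ for all $m,n$. Then there is $a\in[0,1]^{\cN}$ such that
\begin{equation*}
\sum_{m,n\in\cN}a_ma_n\sum_{k\geq1}C_k(m,n)\,V(x_k-y_m-y_n)\geq\frac{1}{2}\sum_{k\geq1}V(x_k)\sum_{m,n\in\cN}C_k(m,n)\;.
\end{equation*}
\end{thm}
\begin{proof}
For $b,b'\in[0,1]^{\cN}$ write
\begin{equation*}
\langle b,b'\rangle_k=\sum_{m,n}b_mb'_n\,C_k(m,n)\;,\qquad P(b)=\sum_kV(x_k)\langle b,b\rangle_k\;.
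\end{equation*}
Choose $a$ to be a point at which the quadratic form $P$ attains its maximum on the cube $[0,1]^{\cN}$. The right hand side of the claim is $P(1,\ldots,1)/2$. Denote the left hand side by $S$. It is real, and it is enough to show that $S\geq P(a)/2$.

Lemma \ref{lem:weight} and Cauchy's inequalities on the polydisc $|y|,|y'|\leq1/4$ give an expansion
\begin{equation*}
V(x-y-y')=\sum_{i,j\geq0}V_{ij}(x)\,y^i(y')^j\;,\qquad V_{00}=V\;,\qquad|V_{ij}(x)|\leq2\cdot4^{i+j}\,V(x)\;.
\end{equation*}
Put $a^{(i)}_n=a_n(y_n/\eta)^i$. Then $a^{(0)}=a$ and every $a^{(i)}$ lies in the cube. By absolute convergence
\begin{equation*}
S=\sum_{i,j\geq0}\eta^{i+j}\sum_kV_{ij}(x_k)\,\langle a^{(i)},a^{(j)}\rangle_k\;.
\end{equation*}
The term $i=j=0$ is $P(a)$. For the other terms we apply the Cauchy--Schwarz inequality, first to each form $\langle\cdot,\cdot\rangle_k$ and then to the sum over $k$. By the choice of $a$ this gives
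\begin{equation*}
\sum_kV(x_k)\,\big|\langle a^{(i)},a^{(j)}\rangle_k\big|\leq P(a^{(i)})^{1/2}P(a^{(j)})^{1/2}\leq P(a)\;.
\end{equation*}
Since $4\eta=1/10$, we conclude that
\begin{equation*}
|S-P(a)|\leq2P(a)\sum_{(i,j)\neq(0,0)}10^{-i-j}=\frac{38}{81}\,P(a)\leq\frac{P(a)}{2}\;.\qedhere
\end{equation*}
\end{proof}

\section{Hecke characters trivial on the base field}\label{sec:characters}
We first describe the fields attached to the characters in $\cG$. The next two lemmas are classical, see \cite[Theorem 2.2]{CT} for the quartic case over $\mathbb{Q}$. We include the short proofs, and we identify Hecke characters of finite order with Galois characters.

\begin{lem}\label{lem:quartic}
Assume $[E:F]=3$ and $r=2$, and let $1\neq\chi\in\cG$. There is a quartic extension $K/F$ with cubic resolvent $E$ such that
\begin{equation*}
\zeta_K(s)=\zeta_F(s)L(s,\chi)\;,\qquad|\disc(K)|=|\disc(F)\disc(E)|\,\Nr\ff(\chi)\;.
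\end{equation*}
Its Galois group is $A_4$ if $E/F$ is cyclic and $S_4$ otherwise. Each $K$ arises from at most three characters.
\end{lem}
\begin{proof}
Let $E(\sqrt{\alpha})$ be the class field of $\chi$. By the projection formula for the Hilbert symbol, the restriction of $\chi$ to $\mathbb{A}_F^\times$ is the character of $F(\sqrt{\Nr_{E/F}\alpha})$. Hence $\Nr_{E/F}\alpha$ is a square in $F$. As $\alpha$ is not a square, it follows that $\alpha\notin F$.

Let $\beta_1,\beta_2,\beta_3$ be square roots of the three conjugates of $\alpha$. The action of $\Gal(\overline{F}/F)$ on the six numbers $\pm\beta_i$ realizes $\rho=\Ind_E^F\chi$ by signed permutation matrices. These have an even number of minus signs because $\beta_1\beta_2\beta_3\in F$. Such matrices form the symmetry group $S_4$ of the tetrahedron with vertices $(e_1,e_2,e_3)\in\{\pm1\}^3$, $e_1e_2e_3=1$.

The image of $\rho$ permutes the coordinate axes transitively, so its order is divisible by $3$. Hence it either contains $A_4$ or fixes a vertex. An element fixing a vertex cannot reverse a coordinate axis, so the second option would force $\chi=1$. Let $K$ be the fixed field of the stabilizer of a vertex. It is a quartic field and $\Ind_K^F1=1\oplus\rho$. Comparing $L$-functions and conductors gives the two formulas. The axes correspond to the three partitions of the vertices into two pairs. Thus $E$ is the cubic resolvent of $K$, and the Galois group is as claimed. Finally, $K$ determines $\rho$, and $\chi$ is a constituent of the restriction of $\rho$ to $\Gal(\overline{F}/E)$.
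\end{proof}

\begin{lem}\label{lem:dihedral}
In case \textup{(D)} let $\chi\in\cG$ have exact order $m\geq3$. Its class field $K$ is a dihedral extension of $F$ of degree $2m$, and $\Ind_E^F\chi$ is a faithful irreducible representation of $\Gal(K/F)$ that is realizable over $\mathbb{R}$.
\end{lem}
\begin{proof}
Let $\sigma$ generate $\Gal(E/F)$. As $\chi(x\cdot\sigma x)=1$ for every id\`ele $x$, we have $\chi\circ\sigma=\chi^{-1}$. Thus $K/F$ is Galois, and any $\tau\in\Gal(K/F)$ lifting $\sigma$ acts on $\Gal(K/E)$ by inversion. The inclusion $\mathbb{A}_F^\times\subset\mathbb{A}_E^\times$ corresponds to the transfer map, which sends $\tau$ to $\tau^2$. Hence $\chi(\tau^2)=1$, that is $\tau^2=1$. The group is therefore dihedral, and $\Ind_E^F\chi$ identifies it with the symmetry group of a regular $m$-gon.
\end{proof}

\begin{cor}\label{cor:functional-eq}
For every $\chi\in\cG$ the Dirichlet series $L(s,\chi)$ has real coefficients, and the function $\Nr\ff(\chi)^{s/2}\gamma(s)L(s,\chi)$ is invariant under $s\mapsto1-s$.
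\end{cor}
\begin{proof}
As $\chi$ is trivial at the infinite places, this function is Hecke's completed $L$-function. If $\chi^2=1$, then up to a constant it is a completed Dedekind zeta function or a quotient of two such functions. Otherwise it is the completed Artin $L$-function of a representation realizable over $\mathbb{R}$, by Lemma \ref{lem:dihedral}. Every such representation has root number $1$ \cite{FQ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:Hecke} with $\theta=1/6$ and with $X$ replaced by a small constant multiple of $X$. Part (1) follows from Lemma \ref{lem:quartic}. Part (2) follows from Lemma \ref{lem:dihedral} with $\rho=\Ind_E^F\chi$. Indeed, $L(s,\rho)=L(s,\chi)$, the conductor of $\rho$ has norm $\Nr\disc(E/F)\cdot\Nr\ff(\chi)$, and fewer than $r$ characters of exact order $r$ share a class field.
\end{proof}

Next we construct the characters used in \S\ref{sec:method}.
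\begin{lem}\label{lem:supply}
There is a set $\cP$ of primes of $F$, split completely in $E$, that satisfies \eqref{eq:density} and has the following property. For each $\fp\in\cP$ there is $\chi_\fp\in\cG$ whose conductor is a product of two distinct primes above $\fp$, and whose restriction to the local units at each of them has exact order $r$.
\end{lem}
\begin{proof}
Enlarging $\Sigma$ only shrinks $\cG$. So we may assume that $\Sigma$ contains the primes dividing $r$, and that the rings of $\Sigma$-integers of $F$ and of $E$ are principal ideal domains. Then
\begin{equation*}
\mathbb{A}_E^\times=E^\times J_E\;,\qquad J_E\coloneqq\prod_{w\mid\Sigma}E_w^\times\times\prod_{w\nmid\Sigma}\mathcal{O}_{E_w}^\times\;,
\end{equation*}
and likewise $\mathbb{A}_F^\times=F^\times J_F$. The group $U=E^\times\cap J_E$ of $\Sigma$-units is finitely generated. Hence there is a finite Galois extension $M/F$ that contains $E$ and all $r$-th roots of all elements of $U$. Let $\cP$ be the set of primes outside $\Sigma$ that split completely in $M$. The prime ideal theorem for $M$ gives \eqref{eq:density} with $\delta=1/[M:F]$.

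Let $\fP$ be a prime of $E$ above $\fp\in\cP$. As $M$ embeds in $E_\fP$ over $E$, the cyclic group $(\mathcal{O}_E/\fP)^\times$ has order divisible by $r$ and the image of $U$ in it consists of $r$-th powers. A character of this group of exact order $r$ thus defines a character $\psi_\fP$ of $J_E/U=\mathbb{A}_E^\times/E^\times$. It has order $r$ and conductor $\fP$, and it is trivial at the places above $\Sigma$.

In case (D) put $\chi_\fp(x)=\psi_\fP(x/\sigma x)$, where $\sigma$ generates $\Gal(E/F)$. This character is trivial on $\mathbb{A}_F^\times$ and has conductor $\fP\cdot\sigma\fP$. In case (Q) choose two distinct primes $\fP,\fP'$ above $\fp$ and put $\chi_\fp=\psi_\fP\psi_{\fP'}$. Both factors restrict on $J_F$ to the quadratic residue symbol modulo $\fp$. So $\chi_\fp$ is trivial on $J_F$, and hence on $\mathbb{A}_F^\times$.
\end{proof}

\section{The matrix of central values}\label{sec:matrix}
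We keep the set $\cP$ and the characters $\chi_\fp$ of Lemma \ref{lem:supply}, together with the notation of \S\ref{sec:method}. All that remains is to prove \eqref{eq:moment}.

\begin{prop}\label{prop:moment}
There are constants $A,B>0$, depending only on $E/F$, with the following property. Let $Z\geq2$ and let $\cN$ be a set of ideals with norms in $[Z,e^\eta Z]$, each a product of two distinct primes of $\cP$. Then there is $a\in[0,1]^{\cN}$ such that
\begin{equation*}
\sum_{\fm,\fn\in\cN}a_\fm a_\fn\,2^{\omega(\fm,\fn)}L(1/2,\chi_\fm\overline{\chi}_\fn)\geq|\cN|\,\big(A\,|\cN|\log Z-BZ\big)\;.
\end{equation*}
\end{prop}
The weight $2^{\omega(\fm,\fn)}$ is the central value of a finite Euler product, which makes up for the drop in the conductor when $\fm$ and $\fn$ have a common factor. Finite Euler products play a similar role in Zagier's $L$-series of non-fundamental discriminants \cite{Zagier}.

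\begin{proof}
For $\fm,\fn\in\cN$ with greatest common divisor $\fg$ define
\begin{equation*}
D_{\fm,\fn}(s)\coloneqq L(s,\chi_\fm\overline{\chi}_\fn)\prod_{\fp\mid\fg}\left(1+\Nr\fp^{2-4s}\right)=\sum_{k\geq1}c_k(\fm,\fn)\,k^{-s}\;.
\end{equation*}
Then $D_{\fm,\fn}(1/2)=2^{\omega(\fm,\fn)}L(1/2,\chi_\fm\overline{\chi}_\fn)$. By \eqref{eq:conductor}
\begin{equation*}
(\Nr\fm\,\Nr\fn)^s\gamma(s)D_{\fm,\fn}(s)=\Nr\ff(\chi_\fm\overline{\chi}_\fn)^{s/2}\gamma(s)L(s,\chi_\fm\overline{\chi}_\fn)\prod_{\fp\mid\fg}\left(\Nr\fp^{2s}+\Nr\fp^{2-2s}\right)\;,
\end{equation*}
and this is invariant under $s\mapsto1-s$ by Corollary \ref{cor:functional-eq}. The other hypotheses of Lemma \ref{lem:afe} are standard properties of Hecke $L$-functions, so the lemma applies with $q=\Nr\fm\,\Nr\fn$.

A pole occurs only for $\fm=\fn$. In that case $q^{1/2}\leq e^\eta Z$ and
\begin{equation*}
0<\Res_{s=1}D_{\fn,\fn}(s)=\prod_{\fp\mid\fn}\left(1+\Nr\fp^{-2}\right)\Res_{s=1}\zeta_E(s)\leq2\Res_{s=1}\zeta_E(s)\;.
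\end{equation*}
Set $x_k=\log(k/Z^2)$ and $y_\fn=\log(\Nr\fn/Z)\in[0,\eta]$. It follows that for every $a\in[0,1]^{\cN}$
\begin{equation}\label{eq:after-afe}
\sum_{\fm,\fn}a_\fm a_\fn D_{\fm,\fn}(1/2)\geq2\sum_{\fm,\fn}a_\fm a_\fn\sum_{k\geq1}\frac{c_k(\fm,\fn)}{\sqrt{k}}\,V(x_k-y_\fm-y_\fn)-B\,|\cN|Z\;,
\end{equation}
where $B=8\sqrt{2}\,e^\eta\,\gamma(1)\gamma(1/2)^{-1}\Res_{s=1}\zeta_E(s)$.

We check next that the matrices $c_k$ are positive semi-definite. Expanding the Euler product gives
\begin{equation*}
c_k=\sum_{\Nr\fa\cdot\Nr\fd^4=k}\Nr\fd^2\,G_{\fa,\fd}\;,\qquad G_{\fa,\fd}(\fm,\fn)\coloneqq\mathbf{1}_{\fd\mid\fm}\,\mathbf{1}_{\fd\mid\fn}\,(\chi_\fm\overline{\chi}_\fn)(\fa)\;.
\end{equation*}
Here $\fa$ and $\fd$ run over the non-zero integral ideals of $E$ and $F$ respectively, and a character takes the value $0$ on ideals that are not coprime to its conductor. Fix $\fa$, and choose an id\`ele $t$ that generates $\fa$ and has component $1$ at all places not dividing $\fa$. Write $\fm\sim\fn$ if $\chi_\fm$ and $\chi_\fn$ agree on the local units at every prime dividing $\fa$. This is an equivalence relation, and
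\begin{equation*}
(\chi_\fm\overline{\chi}_\fn)(\fa)=\mathbf{1}_{\fm\sim\fn}\;\chi_\fm(t)\,\overline{\chi_\fn(t)}\;.
\end{equation*}
Hence $G_{\fa,\fd}$ is block diagonal with blocks of the form $vv^*$. It is positive semi-definite, and so is $c_k$.

We can now apply Theorem \ref{thm:extremal} with $C_k=c_k/\sqrt{k}$. Its convergence hypothesis holds because $V(x_k)\ll_{E,Z}k^{-3/4}$. For the vector $a$ that it provides, \eqref{eq:after-afe} yields
\begin{equation}\label{eq:after-extremal}
\sum_{\fm,\fn}a_\fm a_\fn D_{\fm,\fn}(1/2)\geq\sum_{k\geq1}\frac{V(x_k)}{\sqrt{k}}\sum_{\fm,\fn}c_k(\fm,\fn)-B\,|\cN|Z\;.
\end{equation}
The entries of each $G_{\fa,\fd}$ have a non-negative sum. So we may discard any pairs $(\fa,\fd)$ we wish from the right hand side.

In case (Q) let $\fb$ run over the integral ideals of $E$ and put $\iota(\fb)=\fb^2$. In case (D) let $\fb$ run over the integral ideals of $F$ and put $\iota(\fb)=\fb\mathcal{O}_E$. In both cases $\iota$ is injective and $\Nr\iota(\fb)=(\Nr\fb)^2$. By the definition of $\cG$, every $\chi\in\cG$ satisfies $\chi(\iota(\fb))=1$ if $\iota(\fb)$ is coprime to $\ff(\chi)$, and $\chi(\iota(\fb))=0$ otherwise.

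We keep only the pairs $(\fa,\fd)=(\iota(\fb),\mathcal{O}_F)$ with $\Nr\fb\leq Z$. They have $k\leq Z^2$, and so $V(x_k)\geq V(0)>0$. The conductor of $\chi_\fm\overline{\chi}_\fn$ has at most eight prime factors. The coprimality condition thus forbids at most eight primes from dividing $\fb$, and forbidding one prime lowers the sum of $1/\Nr\fb$ by at most a factor of $2$. Therefore
\begin{equation*}
\sum_{k\geq1}\frac{V(x_k)}{\sqrt{k}}\sum_{\fm,\fn}c_k(\fm,\fn)\geq V(0)\sum_{\fm,\fn}\sum_{\Nr\fb\leq Z}\frac{(\chi_\fm\overline{\chi}_\fn)(\iota(\fb))}{\Nr\fb}\geq\frac{V(0)}{2^{8}}\,|\cN|^2\sum_{\Nr\fb\leq Z}\frac{1}{\Nr\fb}\;.
\end{equation*}
The number of ideals of norm at most $x$ in a number field is asymptotic to a positive multiple of $x$. Hence the last expression is at least $A|\cN|^2\log Z$ for some $A>0$ depending only on $E/F$. Together with \eqref{eq:after-extremal} this proves the proposition.
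\end{proof}

\end{document}
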